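\documentclass{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\title[Nilpotence, K3 surfaces and complete intersections]{Nilpotence of algebraic cycles,\\ K3 surfaces and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
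We prove Voevodsky's nilpotence conjecture for the product of any elliptic K3 surface with any curve, for all Calabi--Yau threefolds with infinite fundamental group, and for all but one family of Borcea--Voisin threefolds. We also prove that every homologically trivial self-correspondence of a very general complete intersection, of any dimension and degree, is nilpotent. Granting the recently announced algebraicity of the Kuga--Satake correspondence, we deduce the Kimura--O'Sullivan conjecture for all K3 surfaces of Picard number at least $4$ and for all those of genus at most $10$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}
We work over $\bbC$. Chow groups, motives and cohomology have rational coefficients. Unless stated otherwise, varieties are smooth, projective and connected.

\subsection*{The nilpotence conjectures}
A cycle $z$ on $X$ is \emph{smash-nilpotent} if $z\times\cdots\times z$ vanishes in $\CH_*(X^n)$ for some $n$. We study the following conjectures, the first of which is due to Voevodsky \cite{Voevodsky}.

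\smallskip
{\it Conjecture $V(X)$: numerically trivial cycles on $X$ are smash-nilpotent.}

\smallskip
{\it Conjecture $N(X)$: homologically trivial elements of $\CH^{\dim X}(X\times X)$ are nilpotent under composition.}
\smallskip

We write $V_1(X)$ for the restriction of $V(X)$ to $1$-cycles. It is equivalent to $V(X)$ when $X$ is a threefold. Conjecture $N(X)$ follows from $V(X\times X)$. It also follows from the conjecture of Kimura and O'Sullivan that the Chow motive $M(X)$ is finite-dimensional \cite{Kimura}.

Bernardara, Marcolli and Tabuada \cite{BMT} proved $V(X)$ in a number of cases where a semi-orthogonal decomposition reduces it to curves, surfaces or Fano threefolds. In dimension three the conjecture is known for uniruled varieties and for varieties dominated by products of curves; see \cite{KS,Sebastian} and the survey \cite{Kahn}. As Kahn points out in \cite[Rem.~1]{Kahn}, it is open even for the product of a curve and a general surface.

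\subsection*{Products with a K3 surface}
Voisin \cite{VoisinRemarks} conjectured that a surface $S$ with $q(S)=0$ and $p_g(S)=1$ satisfies
\begin{equation}\label{eq:voisin}
a\times b=b\times a\ \text{ in }\CH_0(S\times S)\qquad\text{for all }a,b\in\CH_0(S)\text{ of degree }0.
\end{equation}
Our first result shows that this identity between zero-cycles controls the $1$-cycles on every product $S\times Y$. A K3 surface is called \emph{elliptic} if it has a genus one fibration, with or without a section.

\begin{theorem}\label{thm:product}
Let $S$ be an elliptic K3 surface or, more generally, a surface with $q(S)=0$ which satisfies \eqref{eq:voisin}.
\begin{itemize}
\item[(i)] For every variety $Y$ we have $V_1(S\times Y)\Leftrightarrow V_1(Y)$.
\item[(ii)] For every curve $C$, conjecture $V$ holds for $S\times C$ and for every threefold rationally dominated by $S\times C$.
\end{itemize}
\end{theorem}

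\begin{remark}
Elliptic K3 surfaces have $18$ moduli and include all projective K3 surfaces of Picard number $\rho\geq5$. Earlier cases of $V(S\times C)$ rest on the finite-dimensionality of $M(S)$; see \cite{LaterveerSmash}. Our proof does not use it. It combines the theorem of the cube of Ouriachi and Kahn \cite{Kahn} with identity \eqref{eq:voisin}. We derive that identity for elliptic K3 surfaces in \S\ref{sec:inose}, from a construction of Inose \cite{Inose}. For Kummer surfaces and several special families it is proved in \cite{VoisinRemarks,LaterveerVoisin,BL}.
\end{remark}

\subsection*{Calabi--Yau threefolds}
By a Calabi--Yau threefold we mean a threefold with $K_X=0$ and $H^1(X,\cO_X)=0$. A \emph{Borcea--Voisin threefold} is a crepant resolution of $(S\times E)/(\iota,-1)$, where $E$ is an elliptic curve and $\iota$ is a non-symplectic involution of a K3 surface $S$. The pairs $(S,\iota)$ form $75$ families \cite{Nikulin}. The invariant lattice of $\iota$ has rank one only for double planes branched along a smooth sextic.

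\begin{theorem}\label{thm:cy}
Conjecture $V(X)$ holds in the following cases:
\begin{itemize}
\item[(i)] $X$ is a Calabi--Yau threefold with infinite fundamental group;
\item[(ii)] $X$ is a Borcea--Voisin threefold and the invariant lattice has rank $\geq2$.
\end{itemize}
\end{theorem}

By \cite[Thm.~1.1]{BMT}, the noncommutative nilpotence conjecture then holds for the dg categories of perfect complexes on these threefolds.

\subsection*{Very general complete intersections}
Let $Y$ be a variety with finite-dimensional motive, such as a projective space, a Grassmannian or an abelian variety. Let $L_1,\dots,L_c$ be very ample line bundles on $Y$, with $c<\dim Y$.

\begin{theorem}\label{thm:general}
Let $X\subset Y$ be the intersection of very general members of $|L_1|,\dots,|L_c|$. If $H^*(Y)\to H^*(X)$ is not surjective, then $N(X)$ holds.
\end{theorem}

For $Y=\bbP^m$ the hypothesis excludes only linear spaces and odd-dimensional quadrics, which are cellular. Hence $N(X)$ holds for the very general complete intersection of every dimension and multidegree.

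\begin{remark}
Voisin's spreading method \cite{VoisinCI} treats correspondences defined on the whole universal family. Laterveer, Nagel and Peters \cite[Prop.~2.8]{LNP} treat correspondences restricted from $Y\times Y$. Theorem~\ref{thm:general} applies to \emph{all} correspondences, including those defined only after a finite base change of the family. The additional ingredient is a theorem of Bergman and Isaacs on finite group actions on rings.
\end{remark}

\subsection*{Motives of K3 surfaces}
Write $T(S)\subset H^2(S)$ for the transcendental part. Our last result uses the following statement.

\smallskip
{\it {\rm(KS)}: for every projective K3 surface $S$ there are an abelian variety $A$ and a class in $\CH^2(S\times A)$ which induces an injection $T(S)\to H^2(A)$.}
\smallskip

This follows from the algebraicity of the Kuga--Satake correspondence, which is the main theorem of the preprint \cite{OpenAI}. We have not checked that preprint, so we keep (KS) as an explicit hypothesis. None of the preceding theorems uses it.

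\begin{theorem}\label{thm:k3}
Assume {\rm(KS)}. Let $S$ be a projective K3 surface such that $\NS(S)_\bbQ$ contains a class of square $2$, $4$, $6$, $10$, $12$ or $14$. This is the case if $\rho(S)\geq4$, if $S$ is elliptic, or if $S$ has a polarization of degree at most $18$.
\begin{itemize}
\item[(i)] The transcendental motive of $S$ is a direct summand of the Chow motive of an abelian variety. In particular, $M(S)$ is finite-dimensional.
\item[(ii)] The conclusions of Theorem~\ref{thm:product} hold for $S$. In particular, $V$ holds for all Borcea--Voisin threefolds.
\end{itemize}
\end{theorem}

\begin{remark}
Finite-dimensionality was known for Kummer surfaces, for $\rho\geq19$ \cite{Pedrini}, and for special families such as those of \cite{BL,FF}. The idea of combining Kuga--Satake cycles with a nilpotence statement for K3 surfaces of low degree is due to Voisin \cite{VoisinBarlow}, who assumed the variational Hodge conjecture. We reach arbitrary degrees through Huybrechts' theorem on isogenies \cite{HuyIso}.
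\end{remark}

\begin{remark}
We do not treat all K3 surfaces with $\rho\leq3$. For the very general Calabi--Yau section of $\mathrm{Gr}(2,7)$, a case left open in \cite{BMT}, we obtain $N(X)$ but not $V(X)$.
\end{remark}

\section{Preliminaries}
\subsection{Motives}\label{sub:motives}
We use covariant Chow motives, so that
$$\Hom(M(X)(i),M(Y)(j))=\CH_{\dim X+i-j}(X\times Y).$$
For a curve $C$ of genus $g$ with a base point $c$, the projector
$$\pi_1=\Delta_C-c\times C-C\times c$$
defines a motive $M_1(C)$, and $\Sym^{2g+1}M_1(C)=0$ \cite[Thm.~4.2]{Kimura}. If $M$ is finite-dimensional, the numerically trivial endomorphisms of $M$ form a nilpotent ideal; see \cite[Prop.~7.5]{Kimura} and \cite[Prop.~9.1.14]{AK}. The motive of a K3 surface $S$ is a direct sum of Tate motives and of the transcendental motive $t(S)$, whose cohomology is $T(S)$ \cite{KMP}.

\subsection{Smash-nilpotence}\label{sub:smash}
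A morphism $f$ is \emph{$\otimes$-nilpotent} if $f^{\otimes n}=0$ for some $n$, that is, if the underlying cycle is smash-nilpotent. These morphisms form a $\otimes$-ideal. Algebraically trivial cycles are smash-nilpotent \cite{Voevodsky,VoisinRemarks}, so $V$ holds for zero-cycles and for divisors. A morphism from an oddly finite-dimensional motive to an evenly finite-dimensional one is $\otimes$-nilpotent \cite[Prop.~6.1]{Kimura}.

The \emph{theorem of the cube} \cite[Cor.~1]{Kahn} states that a $1$-cycle on $X_1\times X_2\times X_3$ is smash-nilpotent if its push-forwards to the three products $X_i\times X_j$ are.

The next lemma is well known; compare \cite[Thm.~5]{Kahn}.

\begin{lemma}\label{lem:dominate}
If $f\colon Y\dashrightarrow X$ is dominant, then $V_1(Y)\Rightarrow V_1(X)$.
\end{lemma}
\begin{proof}
Blowing up a smooth centre $Z$ adds summands $M(Z)(i)$, $i\geq1$, to $M(Y)$. Their $1$-cycles are zero-cycles on $Z$ or vanish, so $V_1$ is preserved. We may therefore assume that $f$ is a morphism, of relative dimension $r$. For $h$ ample on $Y$, a $1$-cycle $z$ on $X$ is a rational multiple of $f_*(h^r\cdot f^*z)$. If $z$ is numerically trivial, so is the $1$-cycle $h^r\cdot f^*z$.
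\end{proof}

\subsection{Fixed rings}\label{sub:BI}
The theorem of Bergman and Isaacs \cite{BI} reads as follows. Let a finite group $G$ act on an associative ring $R$, not necessarily unital, which has no additive $|G|$-torsion. If the fixed ring $R^G$ is nilpotent, then $R$ is nilpotent.

\section{Zero-cycles on the square of an elliptic K3 surface}\label{sec:inose}
\begin{proposition}\label{prop:voisin}
Every elliptic K3 surface $S$ satisfies \eqref{eq:voisin}.
\end{proposition}

The proof occupies this section. We show that the antisymmetric part of $\CH_0(S\times S)$ is carried by a uniruled fourfold, and then move it along rational curves to a locus where it vanishes.

\subsection*{Reductions}
Let $J$ be the Jacobian fibration of $S$, which is a K3 surface \cite[Ch.~11, \S4]{HuyBook}. A divisor of degree $m>0$ on the fibres defines a rational map $\varphi\colon S\dashrightarrow J$ of degree $m^2$. The points of a general fibre of $\varphi$ differ by torsion on a genus one curve, so $\varphi^*\varphi_*=m^2$ on $\CH_0(S)$. Thus \eqref{eq:voisin} for $J$ implies \eqref{eq:voisin} for $S$. This reduction goes back to \cite{BKL}.

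We may now assume that $S$ has a section and a Weierstrass equation
$$E_t\colon\ y^2=f_t(x)=x^3+a(t)x+b(t),\qquad \deg a\leq8,\quad\deg b\leq12.$$
Put $d=4a^3+27b^2\neq0$, and choose $t$ so that the fibre over $t=0$ is singular. The section and this fibre form a connected union of rational curves, so all their points have the same class $o\in\CH_0(S)$. For $p_1,p_2\in S$, define
$$w(p_1,p_2)=(p_1-o)\times(p_2-o)-(p_2-o)\times(p_1-o)\in\CH_0(S\times S).$$
This function is induced by a correspondence, so it respects rational equivalence on $S\times S$. It is antisymmetric. It is additive in each variable on smooth fibres, and it vanishes when $p_1$ or $p_2$ lies over $t=0$. By the moving lemma, it suffices to show that $w$ vanishes on a dense open subset of $S\times S$.

\subsection*{Inose's pencil}
Write $f_i,a_i,b_i,d_i$ for the values of $f_t,a,b,d$ at $t_i$, and put
$$A=-3a_1a_2,\qquad B=\tfrac{27}{2}b_1b_2,\qquad D=\tfrac1{16}d_1d_2.$$
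For general $(t_1,t_2,s)$, the equation $f_2(x_2)=s^2f_1(x_1)$ defines a smooth plane cubic $\Gamma$, with the regular differential
\begin{equation}\label{eq:theta}
\theta=\frac{s\,dx_1}{f_2'(x_2)}=\frac{dx_2}{s\,f_1'(x_1)}.
\end{equation}
The equation of its Jacobian is classical; see \cite{Inose} and \cite[\S2.1]{KK}. We repeat the computation because we need to keep track of $\theta$.

\begin{lemma}\label{lem:jacobian}
Put $u=-d_1s^2/4$. There is a unique isomorphism $j$ from $\Pic^0(\Gamma)$ to the elliptic curve
\begin{equation}\label{eq:inose}
y^2=x^3+Ax+B+u+D/u
\end{equation}
under which $\theta$ corresponds to $dx/2y$. It is defined over $\bbC(t_1,t_2,s)$.
\end{lemma}
\begin{proof}
Choose $\nu$ with $\nu^3=s$, and put $\alpha=a_1\nu^4$, $\beta=b_1\nu^6$,
$$r=\nu^2x_1-x_2,\qquad z=6rx_2+3r^2+\alpha-a_2.$$
In these coordinates $\theta=-\nu\,dr/z$, and $\Gamma$ becomes
$$z^2=-3r^4-6(\alpha+a_2)r^2-12(\beta-b_2)r+(\alpha-a_2)^2.$$
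The invariants of this binary quartic are
$$I_2=144\alpha a_2,\qquad I_3=432\bigl(4\alpha^3+4a_2^3+27(\beta-b_2)^2\bigr).$$
Hence the Jacobian is $y'^2=x'^3-27I_2x'-27I_3$, with $dr/z$ corresponding to $\pm3\,dx'/y'$. (By $\mathrm{SL}_2$-invariance it is enough to check this rule on $z^2=r^3+pr+q$, where $I_2=-3p$ and $I_3=-27q$.) The substitution $x'=36\nu^2x$, $y'=216\nu^3y$ gives \eqref{eq:inose} and $\theta=\pm dx/2y$. Composing with $-1$ if necessary fixes the sign. Automorphisms of an elliptic curve act faithfully on its differentials, which gives uniqueness. The last assertion follows by Galois descent.
\end{proof}

Let $\widetilde Z$ be the irreducible fourfold with coordinates $(t_1,t_2,u,x,y)$, $u\neq0$, defined by \eqref{eq:inose}. For general points $p_i=(x_i,y_i)\in E_{t_i}$, put $s=y_2/y_1$, so that $P=(x_1,x_2)$ lies on $\Gamma$. Let $H\in\Pic(\Gamma)$ be the class of a line. We obtain a dominant, generically finite rational map
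$$\widetilde\Phi\colon S\times S\dashrightarrow\widetilde Z,\qquad (p_1,p_2)\mapsto\bigl(t_1,t_2,u,j(3P-H)\bigr).$$
Since $A,B,D$ are symmetric, exchanging $t_1$ and $t_2$ while \emph{fixing} $u,x,y$ is an involution of $\widetilde Z$. Let $Z$ be the quotient and $\Phi\colon S\times S\dashrightarrow Z$ the induced map.

\begin{lemma}\label{lem:descent}
The function $w$ is constant on the general fibres of $\Phi$.
\end{lemma}
\begin{proof}
Fix a general $(t_1,t_2,s)$. The curve $\{y_2=sy_1\}\subset E_{t_1}\times E_{t_2}$ is a double cover of $\Gamma$, with involution $(-1,-1)$. This involution preserves $w$. So there is a homomorphism $w_s\colon\Pic(\Gamma)\to\CH_0(S\times S)$ with $w_s(P)=w(p_1,p_2)$. We have $w_s(H)=0$, because $p_1$ is $2$-torsion over the line $x_1=e$ when $f_1(e)=0$. Therefore
$$w(p_1,p_2)=\tfrac13w_s(3P-H).$$
Replacing $s$ by $-s$ preserves $\Gamma$ and $u$. It changes the sign of $w_s$, and also that of $\theta$ and hence of $j$. So $\frac13w_s\circ j^{-1}$ depends only on $(t_1,t_2,u)$. It defines a function $\bar w$ on a dense open subset of $\widetilde Z$, odd in $y$, with $w=\bar w\circ\widetilde\Phi$.

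Exchanging $p_1$ and $p_2$ replaces $s$ by $1/s$ and $u$ by $D/u$. The resulting isomorphism of cubics preserves $H$, and by \eqref{eq:theta} it preserves $\theta$. By the uniqueness in Lemma~\ref{lem:jacobian}, the point $(x,y)$ is unchanged. Since $w$ is antisymmetric,
\begin{equation}\label{eq:sign1}
\bar w(t_2,t_1,D/u,x,y)=-\bar w(t_1,t_2,u,x,y).
\end{equation}

Now fix a general $(t_1,t_2)$. The fibre of $\widetilde Z$ over it is an irreducible surface. It is generically a double cover of the $(x,y)$-plane, with involution $u\mapsto D/u$. The sum of $w$ over a general fibre of $E_{t_1}\times E_{t_2}\dashrightarrow\bbA^2$ is thus a fixed positive multiple of
$$\bar w(t_1,t_2,u,x,y)+\bar w(t_1,t_2,D/u,x,y).$$
These fibres are rationally equivalent zero-cycles, so the sum does not depend on $(x,y)$. It is also odd in $y$, hence zero. Together with \eqref{eq:sign1}, this gives $\bar w(t_2,t_1,u,x,y)=\bar w(t_1,t_2,u,x,y)$.
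\end{proof}

\subsection*{Rational curves}
Identify $\Sym^2\bbP^1$ with $\bbP^2$ through $(e_0:e_1:e_2)=(1:t_1+t_2:t_1t_2)$.

\begin{lemma}\label{lem:uniruled}
Through a general point of $Z$ passes a rational curve whose image in $\bbP^2$ is not a point.
\end{lemma}
\begin{proof}
The polynomials $A,B,D$ homogenize to forms in $e=(e_0,e_1,e_2)$ of degrees $8,12,24$. Put $G=y^2-x^3-Ax-B$. Then $Z$ is an open subset of the hypersurface
$$\overline Z=\{u^2-uG+D=0\}\subset\bbP(1,1,1,4,6,12)$$
of degree $24$, with coordinates $(e,x,y,u)$.

The affine cone over $\overline Z$ has dimension $5$. At a singular point of it we have
$$G=2u,\qquad u^2=D,\qquad uy=0,\qquad u(3x^2+A)=0.$$
For each $e$ there are finitely many solutions with $u\neq0$. The solutions with $u=0$ satisfy $D=G=0$. So the singular locus has dimension at most $3$, and the cone is normal and irreducible. Its subset $\{e=0\}$ has dimension $2$, and $\bbC^*$ acts freely off this subset. Hence $\overline Z$ has a smooth open subset $Z^\circ$, with complement of codimension at least $2$, on which adjunction gives
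$$K_{Z^\circ}=\cO(24-25)=\cO(-1).$$
General complete intersection curves in $\overline Z$ lie in $Z^\circ$ and have negative canonical degree. The criterion of Miyaoka and Mori \cite{MM} says that a variety is uniruled if such a curve passes through its general point. Applying it to a resolution of $\overline Z$, we see that $Z$ is uniruled.

A general fibre of $Z\to\bbP^2$ is birational to
$$y^2=x^3+Au^4x+u^5(u^2+Bu+D),\qquad D\neq0.$$
This is the minimal Weierstrass equation of a K3 surface, which is not uniruled. So the rational curves covering $Z$ are not contained in the fibres.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:voisin}]
By Lemma~\ref{lem:descent} there are dense open subsets $U'\subset S\times S$ and $U\subset Z$ such that $\Phi\colon U'\to U$ is finite \'etale, of degree $n$ say, and $w$ is constant on its fibres. Let $p\in U'$ be general. Lemma~\ref{lem:uniruled} provides $\bbP^1\dashrightarrow U$ with $0\mapsto\Phi(p)$, such that the induced morphism $\bbP^1\to\bbP^2$ is not constant. Some point $\lambda\in\bbP^1$ is then sent to the line $e_2=0$.

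Let $R$ be the smooth projective model of $\bbP^1\times_UU'$, which may be disconnected. It comes with morphisms $\varphi\colon R\to\bbP^1$ and $g\colon R\to S\times S$, and
$$n\,w(p)=w(g_*\varphi^*[0])=w(g_*\varphi^*[\lambda]).$$
The two maps from $R$ to $\Sym^2\bbP^1$ agree. So every point of $g(\varphi^{-1}(\lambda))$ has a coordinate lying over $t=0$, and $w$ vanishes there. Hence $w(p)=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:product}}\label{sec:product}
By Proposition~\ref{prop:voisin}, we may assume that $q(S)=0$ and that $S$ satisfies \eqref{eq:voisin}. The main step is the following.

\begin{proposition}\label{prop:key}
For every curve $C$, every morphism $\gamma\colon M_1(C)\to M(S)$ is $\otimes$-nilpotent.
\end{proposition}
\begin{proof}
The class of $\gamma$ lies in $H^1(C)\otimes H^3(S)=0$, so $\gamma$ is homologically trivial. Choose a point $o\in S$ and let $p=\Delta_S-S\times o$. Since $\Hom(M_1(C),\one)=0$, we have $p\circ\gamma=\gamma$. Write $\tau$ for the exchange of the two factors of a tensor square, and put
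$$\Pi=(1-\tau)\circ(p\otimes p)\in\End(M(S\times S)).$$
By \eqref{eq:voisin}, $\Pi$ acts as zero on $\CH_0(S\times S)$. By the argument of Bloch and Srinivas \cite{BS}, \cite[Thm.~3.1]{VoisinBook}, $\Pi$ is therefore represented by a cycle supported on $W_0\times(S\times S)$, where $W_0\subset S\times S$ is a divisor. Let $W$ be the disjoint union of resolutions of the components of $W_0$. Lifting the cycle to $W\times(S\times S)$ factors $\Pi$ as
$$M(S\times S)\xrightarrow{\ \alpha\ }M(W)(1)\xrightarrow{\ \beta\ }M(S\times S),$$
where $\alpha$ is the pull-back to $W$.

Because of the Tate twist, the morphism
$$z=\alpha\circ(\gamma\otimes\gamma)\colon M_1(C)\otimes M_1(C)\to M(W)(1)$$
is a cycle of dimension \emph{one} on $C\times C\times W$. It is homologically trivial because $\gamma$ is. It is fixed by $\pi_1$ acting on either copy of $C$, so both of its push-forwards to $C\times W$ vanish. On each component of $C\times C\times W$, its push-forward to $C\times C$ is a homologically trivial divisor, which is smash-nilpotent. By the theorem of the cube, $z$ is smash-nilpotent. Consequently
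$$\gamma\otimes\gamma-(\gamma\otimes\gamma)\circ\tau=\Pi\circ(\gamma\otimes\gamma)=\beta\circ z$$
is $\otimes$-nilpotent.

Adjacent transpositions generate the symmetric group. So, modulo the ideal of $\otimes$-nilpotent morphisms, $\gamma^{\otimes n}\equiv\gamma^{\otimes n}\circ\sigma$ for every permutation $\sigma$ of the $n$ factors. Take $n=2g+1$, where $g$ is the genus of $C$, and average over $\sigma$. The average factors through $\Sym^{2g+1}M_1(C)=0$. Hence $\gamma^{\otimes n}$ is $\otimes$-nilpotent, and so is $\gamma$.
\end{proof}

{\bf Item (i)}. The implication $V_1(S\times Y)\Rightarrow V_1(Y)$ follows from Lemma~\ref{lem:dominate}. For the converse, let $(f,g)\colon C\to S\times Y$ be a morphism from a curve. Then
$$(f,g)_*[C]=(f\times g)_*\Delta_C=f(c)\times g_*[C]+f_*[C]\times g(c)+(f\times g)_*\pi_1.$$
The last term is smash-nilpotent, by Proposition~\ref{prop:key} applied to $f_*\colon M_1(C)\to M(S)$. Fix points $o\in S$ and $o'\in Y$. Any two points of a variety are algebraically equivalent, so by linearity every $1$-cycle $z$ on $S\times Y$ satisfies
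$$z\equiv o\times(\mathrm{pr}_Y)_*z+(\mathrm{pr}_S)_*z\times o'$$
modulo smash-nilpotent cycles. If $z$ is numerically trivial, so are both push-forwards. The first is then smash-nilpotent by $V_1(Y)$, and the second because it is a divisor.

{\bf Item (ii)}. Item (i) gives $V_1(S\times C)$, and Lemma~\ref{lem:dominate} gives $V_1(X)$ for every $X$ dominated by $S\times C$. On a threefold, cycles of the other dimensions are covered by \S\ref{sub:smash}.

\section{Proof of Theorem~\ref{thm:cy}}
Recall that a projective K3 surface is elliptic as soon as $\NS(S)$ contains a nonzero class of square zero, and that this is automatic if $\rho\geq5$ \cite[Prop.~11.1.3]{HuyBook}.

{\bf Item (i)}. By the decomposition theorem \cite{Beauville}, $X$ has a finite \'etale Galois cover which is either an abelian threefold or the product $S\times E$ of a K3 surface and an elliptic curve. In the first case we conclude by \cite{KS} and Lemma~\ref{lem:dominate}.

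In the second case, every automorphism of $S\times E$ preserves the Albanese fibration. Since $\mathrm{Aut}(S)$ is discrete, it has the form $(g_S,g_E)$. As $X$ carries no holomorphic $1$-form, there is a deck transformation for which $g_E$ is not a translation. Then $g_E$ has a fixed point, so $g_S$ has none. By the holomorphic Lefschetz formula, $g_S$ acts by $-1$ on $H^{2,0}(S)$, and hence on $T(S)$. The topological Lefschetz formula now gives
$$0=2-(22-\rho)+\mathrm{tr}\bigl(g_S\mid\NS(S)\bigr)\leq2\rho-20.$$
So $\rho\geq10$, the surface $S$ is elliptic, and Theorem~\ref{thm:product}(ii) applies.

{\bf Item (ii)}. The invariant lattice is contained in $\NS(S)$. If its rank is at least $5$, then $S$ is elliptic. If its rank is $2$, $3$ or $4$, Nikulin's classification \cite{Nikulin} shows that it contains $U$, $U(2)$ or $\langle2\rangle\oplus\langle-2\rangle$, where $U$ is the hyperbolic plane. So $S$ is again elliptic. Since $S\times E$ dominates $X$, Theorem~\ref{thm:product}(ii) applies.

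\section{Proof of Theorem~\ref{thm:general}}
Let $k\subset\bbC$ be a countable algebraically closed field over which $Y$ and the $L_i$ are defined. Let $B$ be the affine space $\bigoplus_iH^0(Y_k,L_i)$. Since $X$ is very general, the coefficients of its equations are algebraically independent over $k$. Complete them to a transcendence basis of $\bbC/k$, and let $K$ be the field generated over $k$ by this basis. Then $X$ descends to a variety $X_K$, the extension $K/k(B)$ is purely transcendental, and $\bbC$ is an algebraic closure of $K$. Put $n=\dim X$.

{\bf Step 1}. \emph{The group $\CH^n(X_K\times X_K)$ is spanned by the diagonal and by restrictions of classes on $Y_k\times Y_k$.} This is Voisin's argument \cite{VoisinCI}. Since the $L_i$ are very ample, the scheme
$$\mathcal W=\{(b,y,y')\in B\times Y_k\times Y_k\ :\ y\neq y',\ b(y)=b(y')=0\}$$
is a vector bundle over the complement of the diagonal in $Y_k\times Y_k$. The complement of the diagonal in $X_K\times X_K$ is obtained from the generic fibre of $\mathcal W\to B$ by a purely transcendental extension. By homotopy invariance and localization, $\CH^n(Y_k\times Y_k)$ therefore surjects onto its Chow group. The localization sequence for the diagonal of $X_K$ proves the claim.

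For a finite extension $L/K$ inside $\bbC$, let $I_L\subset\End(M(X_L))$ be the ideal of correspondences which are homologically trivial on $X$.

{\bf Step 2}. \emph{The ring $I_K$ is nilpotent.} Let $i\colon M(X)\to M(Y)$ be induced by the inclusion. By Step 1, any $f\in I_K$ can be written as $\lambda\Delta_X+\gamma|_{X\times X}$. The second term maps $H^*(X)$ into the image of $H^*(Y)$, which is a proper subspace. So $\lambda=0$, and $f=\beta\circ i$ for some $\beta\colon M(Y)\to M(X)$. As in \cite[Prop.~2.8]{LNP}, a product of elements $f_j=\beta_j\circ i$ of $I_K$ can be regrouped as
$$f_1f_2\cdots f_{2m+1}=\beta_1\,(if_2\beta_3)(if_4\beta_5)\cdots(if_{2m}\beta_{2m+1})\,i.$$
Each bracket is a homologically trivial endomorphism of $M(Y)$. By \S\ref{sub:motives}, the product vanishes over $\bbC$ for some $m$ depending only on $Y$. It then vanishes over $K$, since extension of scalars is injective on rational Chow groups.

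{\bf Step 3}. A homologically trivial correspondence on $X$ belongs to $I_L$ for some finite Galois extension $L/K$. The Galois group $G$ acts on $\End(M(X_L))$ by ring automorphisms. It preserves $I_L$, because homological triviality can be tested in $\ell$-adic cohomology. Galois descent for rational Chow groups gives $I_L^G=I_K$. By Step 2 and \S\ref{sub:BI}, the ring $I_L$ is nilpotent. This proves $N(X)$.

\section{Proof of Theorem~\ref{thm:k3}}
We first check the three stated cases of the hypothesis. Each of the numbers $2,4,\dots,18$ is a square times a number in the list. If $S$ is elliptic, the form on $\NS(S)_\bbQ$ is isotropic, so it represents every rational number. If $\rho\geq4$, the form $\NS(S)_\bbQ\oplus\langle-4\rangle$ is indefinite of rank at least $5$. It is isotropic by Meyer's theorem, so $\NS(S)_\bbQ$ represents $4$.

\begin{lemma}\label{lem:split}
Assume {\rm(KS)}. If $N(S)$ holds for a K3 surface $S$, then $t(S)$ is a direct summand of the motive of an abelian variety.
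\end{lemma}
\begin{proof}
By (KS) there is a morphism $\alpha\colon M(A)\to t(S)$ such that $\alpha^*$ is injective on $T(S)$. Let $h$ be ample on $A$ and $g=\dim A$. Define $\beta\colon t(S)\to M(A)$ as the transpose of $\alpha$ followed by intersection with $h^{g-2}$. For $0\neq\sigma\in H^{2,0}(S)$ we have
$$\int_A\alpha^*\sigma\wedge\alpha^*\bar\sigma\wedge h^{g-2}\neq0.$$
So $\alpha\beta$ induces a nonzero endomorphism of the simple Hodge structure $T(S)$, which is therefore invertible. By Cayley--Hamilton, there is a polynomial $F$ over $\bbQ$ such that $F(\alpha\beta)\alpha\beta-\mathrm{id}_{t(S)}$ is homologically trivial. It is nilpotent by $N(S)$. Hence $\alpha\beta$ is an automorphism of $t(S)$.
\end{proof}

We use two permanence properties of the finite-dimensionality of $M(S)$.
\begin{itemize}
\item[(a)] \emph{Specialization.} For a K3 surface, finite-dimensionality means $\bigwedge^{25}M(S)=0$. In a smooth projective family this is the vanishing on a fibre of a fixed relative cycle, so it holds on a countable union of closed subsets of the base \cite[Lem.~3.2]{VoisinBook}. If the base is irreducible and it holds for the very general fibre, it therefore holds for all fibres.
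\item[(b)] \emph{Isogeny.} If two projective K3 surfaces admit a Hodge isometry $H^2(S,\bbQ)\simeq H^2(S',\bbQ)$, then $M(S)\simeq M(S')$ \cite[Thm.~0.2]{HuyIso}.
\end{itemize}

{\bf Item (i)}. Doubling a class of square $2$ if necessary, we may assume that $\NS(S)_\bbQ$ contains a class $h$ of square $2d$, with $2\leq d\leq7$.

For these six values of $d$, the general primitively polarized K3 surface of degree $2d$ is a complete intersection of very ample divisors in
$$\bbP^3,\quad\bbP^4,\quad\bbP^5,\quad\mathrm{Gr}(2,5),\quad\mathrm{OG}(5,10),\quad\mathrm{Gr}(2,6),$$
respectively \cite{Mukai}. These ambient varieties are cellular and carry no holomorphic $2$-form, so Theorem~\ref{thm:general} applies. By Lemma~\ref{lem:split}, the very general K3 surface of degree $2d$ has finite-dimensional motive. The moduli space is irreducible, so by (a) the same holds for every K3 surface with a primitive ample class of square $2d$.

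Let $\Lambda$ be the K3 lattice. Suppose that $\rho(S)=1$. By Witt's theorem there is an isometry $H^2(S,\bbQ)\simeq\Lambda_\bbQ$ sending $h$ to a primitive vector of $\Lambda$ of square $2d$. By the surjectivity of the period map, the transported Hodge structure is that of a K3 surface $S'$. Its Picard group is generated by an ample class of square $2d$. So $M(S)\simeq M(S')$ is finite-dimensional by (b).

Suppose now that $\rho(S)\geq2$. Let $P\subset\NS(S)_\bbQ$ be the plane spanned by $h$ and an ample class not proportional to $h$. Deforming $S$ while keeping the classes in $P$ algebraic gives a smooth projective family, over an irreducible base, whose very general member $S_1$ has $\NS(S_1)_\bbQ=P$. By (a) it suffices to treat $S_1$.

The plane $P$ has signature $(1,1)$. It is therefore spanned by a lattice $\langle2d\rangle\oplus\langle-2m\rangle$, and after rescaling the second vector we may take $m\geq2$. This lattice embeds primitively in $U\oplus U\subset\Lambda$. Witt's theorem and the period map produce a K3 surface $S_2$, isogenous to $S_1$, with $\NS(S_2)=\langle2d\rangle\oplus\langle-2m\rangle$. The first basis vector is primitive, has positive square, and is orthogonal to no class of square $-2$. Up to sign and the action of the Weyl group, it is therefore ample \cite[Ch.~8, \S2]{HuyBook}. So $M(S_2)$ is finite-dimensional, and by (b) so is $M(S_1)$.

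In both cases $M(S)$ is finite-dimensional. Then $N(S)$ holds by \S\ref{sub:motives}, and Lemma~\ref{lem:split} applied to $S$ itself completes the proof of item (i).

{\bf Item (ii)}. By item (i), $M(S)$ is evenly finite-dimensional, while $M_1(C)$ is oddly finite-dimensional. By \S\ref{sub:smash}, every morphism $M_1(C)\to M(S)$ is $\otimes$-nilpotent. This is the conclusion of Proposition~\ref{prop:key}, which is all that the rest of \S\ref{sec:product} uses. The Borcea--Voisin threefolds not covered by Theorem~\ref{thm:cy} come from K3 surfaces of degree $2$, so they are now covered as well.

\end{document}
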